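# Weight filtrations and the smallest nonalgebraic representations of mapping class groups of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible complex representations of dimension at most $(3^g-1)/2$ of the pure mapping class group of a surface of genus $g\ge6$, with any number of punctures and boundary components. Apart from two Weil representations of $\mathrm{Sp}(2g,\mathbb F_3)$, whose dimension is exactly $(3^g-1)/2$, they all come from algebraic representations of $\mathrm{Sp}(2g,\mathbb C)$. In particular, a faithful representation has dimension at least $(3^g-1)/2$.

## 1. Introduction

The action on first homology turns every algebraic representation of $\mathrm{Sp}(2g,\mathbb C)$ into a representation of a mapping class group of genus $g$. We ask in which dimension an irreducible representation of any other kind first appears.

Franks–Handel [FH] and Korkmaz [Ko] classified the representations of dimension at most $2g$, and Kasahara [Ka] those of dimension $2g+1$ for $g\ge7$. For at most one puncture or boundary component, the range was extended to $3g-3$ by Kaufmann–Salter–Zhang–Zhong [KSZZ] and to $4g-4$ by Brevidelli [Br].

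The closest earlier work is that of Kim–Wan [KW]. For the same surfaces and $g\ge4$, they show that the first irreducible dimension above $2g$ is $2g^2-g-1$. They also show that an irreducible representation of polynomially bounded dimension factors through $\mathrm{Sp}(2g,\mathbb Z)$ for large $g$, and that nonseparating twists are unipotent in dimensions below $2^g-1$.

We determine the exact threshold for every $g\ge6$. As in [Ko], we induct on the genus by restricting to subsurfaces. The restrictions are controlled by Mochizuki's theorems on semisimple local systems, which have also recently been applied to $\mathrm{Aut}(F_n)$ in [W].

### 1.1. Statement of the classification result

**Setting.** Let $S$ be a compact connected oriented surface of genus $g$, possibly with boundary and punctures. Its mapping class group $\mathrm{Mod}(S)$ fixes both pointwise. Let $\rho_0:\mathrm{Mod}(S)\to\mathrm{Sp}(2g,\mathbb Z)$ be the action on the homology of the closed-up surface. A representation is *algebraic* if it is the composite of $\rho_0$ with a rational representation of $\mathrm{Sp}(2g,\mathbb C)$.

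The group $\mathrm{Sp}(2g,\mathbb F_3)$ has exactly two irreducible representations of dimension $(3^g-1)/2$ [TZ]. We call their pullbacks to $\mathrm{Mod}(S)$ the *odd Weil representations*. They have nontrivial finite image, so they are not algebraic.

**Theorem 1.1.** *Let $g\ge6$, and let $\phi:\mathrm{Mod}(S)\to\mathrm{GL}(n,\mathbb C)$ be irreducible.*

1. *If $n<(3^g-1)/2$, then $\phi$ is algebraic.*
2. *If $n=(3^g-1)/2$, then $\phi$ is algebraic or conjugate to an odd Weil representation.*

**Remark 1.2.** Part (1) is false for $g=3,4$, because $\mathrm{Sp}(6,\mathbb F_2)$ and $\mathrm{Sp}(8,\mathbb F_2)$ have irreducible representations of dimensions $7$ and $35$. For $g=5$ we prove it only for $n<92$. The range $92\le n\le120$ is left open.

**Corollary 1.3.** *Let $g\ge6$. In every representation of $\mathrm{Mod}(S)$ of dimension less than $(3^g-1)/2$, all Dehn twists and the group $\ker\rho_0$ act unipotently. No such representation is faithful.*

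Indeed, the theorem applies to each composition factor, and $\ker\rho_0$ contains a nonabelian free group.

### 1.2. Proof of Theorem 1.1

Replacing punctures by boundary components gives a group that surjects onto $\mathrm{Mod}(S)$. We therefore assume from now on that there are no punctures.

A *module* is a finite dimensional complex representation. It is *tame* if all its composition factors are algebraic, and *wild* otherwise. Let $d(g)$ be the least dimension of a wild module over all surfaces of genus $g$. Put
$$D(4)=23,\qquad D(5)=92,\qquad D(g)=(3^g-1)/2\quad(g\ge6).$$
We say that a module *has unipotent twists* if the twists along all nonseparating curves and all boundary curves act unipotently.

**Theorem 1.4.** $d(4)\ge23$.

In the next two theorems, $g\ge5$, $V$ is a wild irreducible $\mathrm{Mod}(S)$-module, and $d(g-1)\ge D(g-1)$ is assumed.

**Theorem 1.5.** *If $V$ has unipotent twists, then $\dim V\ge4D(g-1)$.*

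**Theorem 1.6.** *If $V$ does not have unipotent twists and $\dim V<4D(g-1)$, then $\dim V\ge(3^g-1)/2$. In case of equality, $V$ factors through $\mathrm{Sp}(2g,\mathbb F_3)$.*

We have $4D(4)=D(5)$, and $4D(g-1)>D(g)$ for $g\ge6$. Induction gives $d(g)\ge D(g)$ for all $g\ge4$. For $g\ge6$, a wild irreducible module of dimension $D(g)$ falls under the last sentence of Theorem 1.6. This proves Theorem 1.1, given the three theorems. ∎

### 1.3. Outline of paper

Section 2 collects known results. Sections 3 and 4 relate wildness to the subgroups that push a boundary component around the surface. Section 5 studies the removal of one handle. Theorems 1.5, 1.6 and 1.4 are proved in Sections 6, 7 and 8. A matrix computation is postponed to Section 9.

**Notation.** We write $t_c$ for the twist along $c$ and for its action on a module. The logarithm of its unipotent part is $N_c$, and $V_\lambda(c)$ is its generalized $\lambda$-eigenspace.

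Cutting $S$ along a multicurve $C$ gives $S_C$. The two *sides* of a curve $c$ are the boundary components $c^\pm$ of $S_c$. For a boundary curve $c$ we set $S_c=S$.

A *handle* is a one-holed torus $F\subset S$, with boundary $\delta$, complement $F^c$, and curves $a,b$ meeting once. Then $\mathrm{Mod}(F)$ is the braid group $B_3$. The element $\iota=(t_at_b)^3$ is central in it, and $\iota^2=t_\delta$. The *types* of a module are its composition factors under $\mathrm{Mod}(F)$. The standard two-dimensional type is $H$.

Finally, $\beta(h)=2^{h-1}(2^h-1)$.

## 2. Preliminaries

### 2.1. Generalities on mapping class groups

We use the following facts for $g\ge2$. For the first four see [Ka, §§2–3] and [FM].

**(F1)** The abelianization of $\mathrm{Mod}(S)$ is $\mathbb Z/10$ for $g=2$ and trivial for $g\ge3$. Boundary twists vanish in it, so they have determinant $1$ on every module.

**(F2)** $\mathrm{Mod}(S)$ is generated by the twists along the following nonseparating curves:

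- the curves $a_i,b_i$ of disjoint handles $F_1,\dots,F_g$;
- curves $c_i$ ($i<g$), where $c_i$ bounds a pair of pants with $a_i$ and $a_{i+1}$, meets $b_i$ and $b_{i+1}$ once, and misses the other handles;
- curves $e_j$, which meet $b_1$ once and miss all other $a_i,b_i$.

**(F3)** If $\ker(t_a-\lambda)=\ker(t_b-\lambda)$ for a handle, this space is a submodule. If $t_a=t_b$ on a module, the action factors through the abelianization.

**(F4)** A module of dimension less than $2g$ factors through the abelianization. For $g\ge3$, a module of dimension $2g$ is trivial or symplectic [FH, Ko].

**(F5)** For closed $S$, the group $\ker\rho_0$ is normally generated by $t_\delta$ if $g=2$, and by a genus one bounding pair map if $g\ge3$ (Powell, Johnson; see [FM]).

**(F6)** A representation of $\mathrm{Sp}(2g,\mathbb Z)$ agrees with a rational representation on a subgroup of finite index [BMS, §16]. Hence it is rational if transvections act unipotently. The cube of a primitive transvection normally generates the level $3$ subgroup [Me].

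**(F7)** For $g\ge3$, every proper subgroup of $\mathrm{Mod}(S)$ has index at least $\beta(g)$ [BGP].

If $g\ge3$, then $S_c$ has a component of genus at least $2$, which acts on $V_\lambda(c)$. By (F1), $\lambda$ is a root of unity. All modules used in our proofs arise from such a surface by restriction and passage to subquotients. We therefore assume throughout that twists are quasi-unipotent.

### 2.2. Types and idempotents

A simple $B_3$-module of dimension at most $3$ is determined by the eigenvalues of $t_a$, and $t_a$ has one Jordan block for each eigenvalue [TW]. In particular, it is algebraic if $t_a$ is unipotent. In dimension $2$, with eigenvalues $\lambda_1,\lambda_2$, the ratio $\lambda_1/\lambda_2$ is not a primitive sixth root of unity, and
$$\iota=-(\lambda_1\lambda_2)^3,\qquad t_\delta=(\lambda_1\lambda_2)^6. \tag{2.1}$$

Suppose $(t_a-\lambda_1)(t_a-\lambda_2)=0$ on a $B_3$-module and $\lambda_1/\lambda_2$ has order $3$ or $4$. The corresponding Hecke algebra is semisimple, so the module is a sum of simple modules of dimension at most $2$. We also recall that nilpotent quotients of $B_3$ are abelian.

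Let a group $G$ act on $V$, and choose some isomorphism classes of composition factors. Lifting from the semisimple quotient gives an idempotent $e$ in the image of $\mathbb C[G]$ that is $1$ on the chosen factors and $0$ on the others. It acts on every $G$-subquotient, the functor $X\mapsto eX$ is exact, and $e$ commutes with every operator that commutes with $G$.

### 2.3. Weight filtrations

The weight filtration of a nilpotent operator $N$ is the unique finite increasing filtration $M$ with $NM_j\subset M_{j-2}$ and $N^j:\mathrm{Gr}_j\cong\mathrm{Gr}_{-j}$ for $j\ge0$.

**Theorem 2.1 (Mochizuki).** *Let $\Sigma$ be a compact surface with $\chi(\Sigma)<0$. Let $V$ be a semisimple $\mathrm{Mod}(\Sigma)$-module, and $C$ a multicurve of essential nonperipheral curves.*

1. *The weight filtration $M(C)$ of $\sum_{c\in C}s_cN_c$ is independent of the numbers $s_c>0$. In particular, each $N_c$ lowers it by $2$.*
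2. *$\mathrm{Mod}(\Sigma_C)$ acts semisimply on $\mathrm{Gr}^{M(C)}V$.*
3. *If $C\subset C'$, then $M(C')$ induces on $\mathrm{Gr}^{M(C)}_jV$ the weight filtration of $\sum_{c\in C'}N_c$, centred at $j$.*

These are general results on semisimple local systems, specialized as follows. The group $\mathrm{Mod}(\Sigma)$ is the orbifold fundamental group of a moduli space of curves with nonzero tangent vectors at marked points. This space has a finite cover with a smooth normal crossing compactification over the Deligne–Mumford one [BP]. The local monodromies at the stratum of $C$ are powers of the $t_c$. Passing to finite index changes neither semisimplicity nor the filtrations.

Part (2) is the semisimplicity of graded nearby cycles ([M2, Theorem 19.49]; see also [BBT, Theorem 9.19]), applied after blowing up the stratum. Parts (1) and (3) are the constancy and sequential compatibility theorems of [M1, §7]. They apply to the harmonic metric given by [M2], after a local ramified cover makes the monodromies unipotent.

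We use two consequences repeatedly. A normal subgroup of $\mathrm{Mod}(\Sigma_C)$ that acts unipotently is trivial on $\mathrm{Gr}^{M(C)}V$. And if $d$ is disjoint from $C$, then
$$N_d=0\text{ on }\mathrm{Gr}^{M(C)}V\quad\Longrightarrow\quad M(C\cup d)=M(C). \tag{2.2}$$

## 3. Pushing subgroups

For a boundary component $p$ of $\Sigma$, let $\Pi_p=\Pi_p(\Sigma)$ be the kernel of the homomorphism obtained by capping $p$ with a disk. It is a quotient of the fundamental group of the unit tangent bundle of the capped surface. Up to a power of $t_p$, the push along a simple loop $\gamma$ is $t_{\gamma'}t_{\gamma''}^{-1}$, where $\gamma',\gamma''$ run on the two sides of $p$. In positive genus, $\Pi_p$ is generated by $t_p$ and the conjugates of one push along a nonseparating simple loop.

If $\Sigma$ has genus at least $2$ and another boundary component, capping is split and induces an isomorphism of abelianizations. In that case
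$$\Pi_p\text{ has no nontrivial }\mathrm{Mod}(\Sigma)\text{-invariant character.} \tag{3.1}$$

We call $p$ *inert* for a module if $\Pi_p$ acts unipotently. Equivalently, $\Pi_p$ is trivial on every composition factor. A $\mathrm{Mod}(S)$-module has *inert sides* if $a^\pm$ are inert in $S_a$ for every nonseparating $a$.

### 3.1. Commutators of pushes

Let $\Sigma$ have genus $h$. Choose a subsurface $R_0$ of genus $h$ with connected boundary, and join it to $p$ by a pair of pants to get $R^*$. The group $\Lambda=\Pi_p(R^*)$ is generated by $t_p$ and the pushes $u_1,v_1,\dots,u_h,v_h$ along standard generators of $\pi_1(R_0)$.

A module satisfies the *Heisenberg relations at $p$ with constant $\theta$* if $t_p$ is scalar, $[u_i,v_i]=\theta^{\pm1}$, and all other pairs of these generators commute.

**Lemma 3.1.** *Let $g\ge2$. Let $Z\ne0$ be a $\mathrm{Mod}(S_a)$-subquotient of a $\mathrm{Mod}(S)$-module, on which $t_a=\mu$ and $t_\delta=\nu$ are scalars. Let $\ell$ be the order of $\theta=\nu/\mu^2$.*

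1. *$\dim Z\ge\ell^{g-1}$.*
2. *If $\iota$ acts on $Z$ as a scalar, then $Z$ satisfies the Heisenberg relations at $a^+$ with constant $\theta$. If also $\theta=1$, all of $\Pi_{a^+}$ acts through an abelian group.*

*Proof.* The element $s=t_\delta t_{a^+}^{-1}t_{a^-}^{-1}$ moves one side of $a$ once around the other. The standard relations of the two-strand surface braid group say that $\Pi_{a^+}$ and $\Pi_{a^-}$ commute modulo the normal closure of $s$. When $s$ is central, the commutator of pushes of $a^+$ and $a^-$ along loops $x,y$ is $s^{\pm\langle x,y\rangle}$, where $\langle\,,\rangle$ is the intersection number.

Consider the ordered monomials in the $u_i^+,v_i^+$ with exponents in $[0,\ell)$. They are eigenvectors, with distinct characters, for conjugation by the $u_i^-,v_i^-$. Thus $\ell^{2(g-1)}\le(\dim Z)^2$, which is (1).

For (2), $\iota$ exchanges the sides of $a$ and is the identity on $F^c$. So the two pushing groups have the same image, and corresponding pushes agree up to scalars. ∎

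### 3.2. Detection on four-holed spheres

**Lemma 3.2.** *Take a pants decomposition of the surface obtained from $\Sigma$ by capping $p$. Suppose that $p$ is inert in each four-holed sphere obtained by placing $p$ in one of the pants. Then $p$ is inert in $\Sigma$.*

*Proof.* By induction it suffices to cut along one curve $\gamma$, assuming that $p$ is inert in each resulting piece. We may assume that the module is irreducible, so $t_p=1$.

The group $\Pi_p(\Sigma_{\gamma'})$ is trivial on $\mathrm{Gr}^{M(\gamma')}$ and contains $t_{\gamma'}t_{\gamma''}^{-1}$. Hence $N_{\gamma''}=N_{\gamma'}=0$ there. By (2.2) and symmetry,
$$M(\gamma')=M(\gamma'\cup\gamma'')=M(\gamma'')=:M.$$

If $\gamma$ separates, $\Pi_p$ is generated by $\Pi_p(\Sigma_{\gamma'})$ and $\Pi_p(\Sigma_{\gamma''})$. Both are trivial on $\mathrm{Gr}^M$, and we are done.

Otherwise $\Pi_p$ is generated by $\Pi_p(\Sigma_{\gamma'})$ and a push carrying $\gamma'$ to $\gamma''$. So $\Pi_p$ preserves $M$. Being normal, it acts semisimply, and the module is isomorphic to $\mathrm{Gr}^M$ as a $\Pi_p$-module. The push along $\gamma$ is therefore trivial. So are its conjugates, which generate $\Pi_p$ together with $t_p$. ∎

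Call a planar subsurface of $S$ *good* if its complement is connected and it contains at most one component of $\partial S$.

**Corollary 3.3.** *Let $g\ge3$ and let $V$ have unipotent twists. If $\mathrm{Mod}(P)$ acts unipotently for every good four-holed sphere $P$, then $V$ has inert sides.*

*Proof.* Cap $a^+$ in $S_a$. Choose a pants decomposition in which each pair of pants has connected complement and contains at most one boundary component. For its dual graph, take a loopless $2$-connected cubic graph and attach the legs at new vertices on its edges. Inserting $a^+$ gives good spheres, except for one sphere $P'$ with boundary $a^+,a^-,c_1,c'$.

Attach a pair of pants to $P'$ along $c'$, obtaining a sphere with boundary $a^+,a^-,c_1,c_2,c_3$ and connected complement. Apply Lemma 3.2 to $c_1$, using a curve that separates $\{a^+,c_2\}$ from $\{a^-,c_3\}$. Both resulting four-holed spheres are good, so $c_1$ is inert. So are $c_2$ and $c_3$.

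Capping all three leaves an annulus, whose twist $t_a$ is unipotent. Thus $\mathrm{Mod}(P')$ acts unipotently, and Lemma 3.2 applies to $a^+$. The same holds for $a^-$. ∎

## 4. Representations with inert sides

**Lemma 4.1.** *Let $V$ have inert sides, and let $C\neq\emptyset$ be a multicurve with $S_C$ connected. Then every boundary component of $S_C$ is inert.*

*Proof.* This is clear for the sides of $C$. For $p\subset\partial S$, let $c$ bound a pair of pants with $p$ and one side of $C$. Then $c$ is nonseparating, so pushing $c$ in the complement of these pants is unipotent. After that side of $C$ is capped, this pushing group becomes $\Pi_p$. ∎

**Lemma 4.2.** *Let $g\ge2$. An irreducible module $V$ with inert sides and $t_\delta=1$ is algebraic.*

*Proof.* By Theorem 2.1(2), $\mathrm{Mod}(F^c)$ acts semisimply on $V$. Its pushing subgroups die when all boundary components of $S_a$ are capped. They are therefore unipotent by Lemma 4.1, and hence trivial on $V$.

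For $p\subset\partial S$, the group $\Pi_p(F^c)$ normally generates $\Pi_p(S)$. The group $\Pi_\delta(F^c)$ contains a genus one bounding pair map if $g\geq3$. Now apply (F5) and (F6). ∎

**Corollary 4.3.** *Let $g\ge2$. If $\mathrm{Mod}(F)$ acts on $V$ semisimply with algebraic types, then $V$ is tame. If in addition $\iota$ is scalar, all types of $V$ are trivial.*

*Proof.* We may assume that $V$ is irreducible. On $\mathrm{Gr}^{M(a)}_j$ we have $t_a=t_\delta=1$ and $\iota=(-1)^j$. By Lemma 3.1, $\Pi_{a^\pm}$ acts there through an abelian group. This group is generated by products of commuting unipotent twists, so the sides are inert and Lemma 4.2 applies. The last assertion holds because $\rho_0(\iota)$ is not central in $\mathrm{Sp}(2g,\mathbb C)$. ∎

**Theorem 4.4.** *Let $g\ge3$. A wild irreducible module $V$ with inert sides has dimension at least $4^g$.*

*Proof.* We use the generators (F2). Let $O$ be the largest $\mathrm{Mod}(F_g)$-submodule with algebraic composition factors. It is invariant under every generator except possibly $t_{c_{g-1}}$.

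That twist lies in $\Pi\, t_{a_g}$, where $\Pi$ pushes a side of $a_{g-1}$. Let $\mathcal A$ be the image of $\mathbb C[\Pi]$, with $\mathrm{Mod}(F_g)$ acting by conjugation. Its augmentation ideal is nilpotent, and the successive quotients of its powers are quotients of tensor powers of $H_1(\Pi;\mathbb C)$. So $\mathcal A$ has algebraic composition factors. The equivariant map $\mathcal A\otimes O\to V$ therefore lands in $O$. Hence $O$ is a $\mathrm{Mod}(S)$-submodule.

If $O=0$, a simple submodule for $\prod\mathrm{Mod}(F_i)$ is a tensor product of $g$ nonalgebraic types. Each has dimension at least $4$ by §2.2, as required.

Suppose $O=V$. Put $A=\{a_i\}$, $B=\{b_i\}$ and $\Delta=\{\partial F_i\}$. By Lemma 4.1 the planar group $\mathrm{Mod}(S_A)$ acts unipotently. So by (2.2), $M(A)$ is unchanged when disjoint curves are added to $A$. The same holds for $B$.

On $\mathrm{Gr}_j^{M(\Delta)}$ the handle groups act through a rational representation of $\mathrm{SL}(2,\mathbb C)^g$. Grade it by the weights of the diagonal $\mathrm{SL}(2,\mathbb C)$. By Theorem 2.1(3), $M(A)_r$ induces the sum of the weight spaces of weight at most $r-j$. Likewise $M(B)_s$ induces the sum of those of weight at least $j-s$. These meet only if $r+s\ge2j$.

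Let $-k$ be the lowest weight of $M(\Delta)$. It follows that $-2k$ is the least value of $r+s$ with $M(A)_r\cap M(B)_s\neq0$, and that
$$E:=M(\Delta)_{-k}=\sum_{r+s=-2k}M(A)_r\cap M(B)_s .$$
Thus $E$ depends only on $M(A)$ and $M(B)$. A second system of handles $(A',B')$ gives the same $E$ whenever $A\cup A'$ and $B\cup B'$ are multicurves. The twists along the curves of any such system preserve $E$.

Every generator occurs in such a system. For $e_j$, replace $a_1$ by $e_j$. For $c_i$, replace $a_i$ by $c_i$, and replace $b_{i+1}$ by a boundary curve of a neighbourhood of $b_i\cup c_i\cup b_{i+1}$.

Hence $E=V$ and $N_\delta=0$. The types are algebraic, so $t_\delta=1$. Lemma 4.2 now contradicts wildness. ∎

## 5. Restriction to a handle and its complement

Let $V$ be irreducible and $g\ge3$. By Theorem 2.1,
$$\mathrm{Gr}^{M(\delta)}V=\bigoplus_iU_i\otimes V_i,$$
with $U_i$ simple for $\mathrm{Mod}(F)$ and $V_i$ simple for $\mathrm{Mod}(F^c)$. Put
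$$Q=\bigoplus_{V_i\text{ wild}}U_i,\qquad m=\dim Q.$$
Up to isomorphism, $Q$ is independent of the handle. The number $m$ counts the wild $\mathrm{Mod}(F^c)$-factors of $V$, so
$$\dim V\ge m\,d(g-1). \tag{5.1}$$
Thus only the case $m\le3$ needs work.

Call an idempotent in the image of $\mathbb C[\mathrm{Mod}(F^c)]$ *wild* if it kills every tame composition factor. One example is the idempotent $e_w$ that selects all the wild factors.

**Lemma 5.1.** *Let $m\le3$. Let $R\supset F$ be a subsurface, and let $e$ be a wild idempotent commuting with $\mathrm{Mod}(R)$, such that $\mathrm{Mod}(R)$ acts nontrivially on $eV$. Assume that $R$ has genus at least $3$, or that it has genus $2$ and $t_a$ is unipotent.*

*Then $Q=W$ or $Q=W\oplus\chi$, where $W$ is simple of dimension at least $2$ and $\chi$ is a character. For every wild idempotent $e'$, the $\mathrm{Mod}(F)$-module $e'V$ is semisimple with types in $Q$.*

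*Proof.* A summand of $\mathrm{Gr}_j$ with $j>0$ also occurs in $\mathrm{Gr}_{j-2},\dots,\mathrm{Gr}_{-j}$, and $\mathrm{Gr}_{-j}\cong\mathrm{Gr}_j$. If $Q$ has a summand of dimension at least $2$, then $m\le3$ forces all wild $V_i$ into weight $0$. So $e'V\cong e'\mathrm{Gr}_0V$, and the assertions follow.

Suppose instead that $Q$ is a sum of characters. We show that $t_a=t_b$ on $eV$, which contradicts (F1) and (F3).

This is clear if $eV$ has only weight $0$. It is also clear if all the characters coincide, for then $B_3$ has nilpotent image. In the remaining case, $eV$ has a character $\chi$ in weights $\pm1$, and its weight $0$ part has a different character. Then $t_a$ is not unipotent, so $R\smallsetminus F$ has genus at least $2$.

The generalized $\chi(t_a)$-eigenspace of $t_a$ in $eV$ has just two graded pieces, identified by $N_\delta$. So $\mathrm{Mod}(R\smallsetminus F)$ acts on it by block matrices $\begin{pmatrix}X&Y\\0&X\end{pmatrix}$. The function $\operatorname{tr}(X^{-1}Y)$ is a homomorphism to $\mathbb C$ that is nonzero on $t_\delta$. This contradicts (F1). ∎

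## 6. The case of unipotent twists

### 6.1. Planar surfaces

Let $P$ be a four-holed sphere, and $U$ a nontrivial simple $\mathrm{Mod}(P)$-module on which all twists are unipotent. Then
$$N_x^2\ne0\text{ on }U\text{ for some curve }x\subset P. \tag{6.1}$$
Indeed, the boundary twists are trivial, so the lantern relation reads $t_xt_yt_z=1$. If $N_x^2=N_y^2=0$, then $\dim U\le2$, because $U$ is simple under two square-zero operators. Dimension $1$ gives the trivial module. In dimension $2$, the traces of $t_x,t_y,t_xt_y$ are all $2$, which forces reducibility.

**Lemma 6.1.** *Let $\Sigma$ be a six-holed sphere, and $U$ a nontrivial simple module on which all twists are unipotent. Suppose that $\mathrm{Mod}(\Sigma_c)$ acts trivially on $\mathrm{Gr}_j^{M(c)}U$ for every nonperipheral $c$ and every $j\ne0$. Then exactly two boundary components are inert.*

*Proof.* Let $k$ be the largest weight of any $M(c)$. Lemma 3.2 gives a four-holed sphere whose group is not unipotent on $U$, so $k\ge2$ by (6.1). Put $E_c=M(c)_{-k}$. It is fixed pointwise by $\mathrm{Mod}(\Sigma_c)$.

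Let $c,d$ be disjoint and put $L=M(c\cup d)$. By Theorem 2.1(3), the weights of $L$ lie in $[-k,k]$. We claim that
$$N_dU\cap L_{-k}\subset E_d.$$
Take $u\ne0$ on the left, with nonzero leading class in $\mathrm{Gr}^{M(d)}_j$. If $j\neq0$, then $L$ has only the weight $j$ on this piece, so $j\le-k$, as claimed.

If $j=0$, the class lies in $N_d\mathrm{Gr}_2$. It also lies in $N_c\mathrm{Gr}_0$, because it has negative weight for $N_c$. But in the decomposition
$$\mathrm{Gr}_0=N_d\mathrm{Gr}_2\oplus\ker(N_d:\mathrm{Gr}_0\to\mathrm{Gr}_{-2}),$$
the operator $N_c$ kills the first summand and preserves the second. So the class is zero, a contradiction.

The claim and its symmetric version give
$$N_c^{k-1}N_dU\subset E_c\cap E_d. \tag{6.2}$$

Choose $c$ with $N_c^k\ne0$, and one side of $c$. On $U$, the twist $t_c$ is a product of twists along curves $d$ on that side, each enclosing exactly two holes. Hence $N_c^{k-1}N_d\ne0$ for some such $d$. By (6.2), $E_d\neq0$, so we may assume that $c$ itself encloses two holes.

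Repeat the argument on the other side of $c$. We obtain $0\ne u\in E_c\cap E_d$, where $c$ and $d$ enclose disjoint pairs of holes.

If $p$ is one of the two remaining holes, $\Pi_p$ is generated by pushes along loops that miss $c$ or miss $d$. So $\Pi_p$ fixes $u$. Being normal, it fixes $U$. A third inert hole would make $U$ trivial. ∎

For a good four-holed sphere $P$, let $e_P$ select the nontrivial $\mathrm{Mod}(P)$-factors of $V$. Planar subsurfaces act unipotently on tame modules, so $e_P$ is a wild idempotent for every handle disjoint from $P$.

**Proposition 6.2.** *Suppose that $V$ has unipotent twists and some $e_P\ne0$. Then there are a good four-holed sphere $P$, an integer $k\ge g-4$, and disjoint curves $a_1,\dots,a_k$ whose union does not separate $S\smallsetminus P$, such that*
$$N_{a_1}\cdots N_{a_k}e_P\ne0 .$$

*Proof.* Choose such data with $k\ge0$ maximal, and suppose $k\le g-5$. Cut $S$ along the $a_i$ to get $S'$, of genus at least $5$. Its group acts on $Z=N_{a_1}\cdots N_{a_k}V$. We consider only good spheres that miss the $a_i$ and have connected complement in $S'$.

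For any such four-holed sphere $P'$, maximality shows that the nonseparating twists of $S'\smallsetminus P'$ fix $e_{P'}Z$. This surface has genus at least $2$, so its whole mapping class group fixes $e_{P'}Z$.

Let $\Sigma$ be such a sphere with six holes, and $U$ a nontrivial $\mathrm{Mod}(\Sigma)$-factor of $Z$. For $P'\subset\Sigma_c$ we have $N_ce_{P'}U=0$. So $\mathrm{Mod}(P')$ is unipotent on $\mathrm{Gr}^{M(c)}_jU$ for $j\ne0$. By Lemma 3.2 and Theorem 2.1(2), all of $\mathrm{Mod}(\Sigma_c)$ is trivial there. By Lemma 6.1, $U$ is pulled back by capping the holes outside a four-element set $I(U)$.

A four-holed sphere $P'\subset\Sigma$ partitions the holes into four parts. If $I(U)$ meets every part, then $\mathrm{Mod}(P')$ surjects onto the capped group, and $e_{P'}U=U$. Otherwise it acts by commuting twists, and $e_{P'}U=0$.

First let $\Sigma$ miss $\partial S$. All the $P'\subset\Sigma$ are then equivalent under $\mathrm{Mod}(S')$, so $r=\dim e_{P'}Z$ is constant. Let $n$ be the total dimension of the nontrivial factors $U$.

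There are $15$ four-element sets of holes. A partition of shape $(3,1,1,1)$ has $3$ transversals, and one of shape $(2,2,1,1)$ has $4$. Averaging over each shape gives
$$r=3n/15=4n/15.$$
Thus $r=0$.

Since $e_PZ\neq0$, the sphere $P$ contains a boundary component $p$ of $S$. Choose $\Sigma\supset P$ and a nontrivial factor $U$. Some partition has $I(U)$ as a transversal and does not have $\{p\}$ as a part. Its sphere $P'$ misses $\partial S$ and has $e_{P'}Z\ne0$. This contradicts $r=0$. ∎

### 6.2. Proof of Theorem 1.5

By Theorem 4.4, Corollary 3.3 and (5.1), we may assume that some $e_P\ne0$ and that $m\le3$. Take $P$ and $a_1,\dots,a_k$ from Proposition 6.2, and disjoint handles $F_i\supset a_i$ outside $P$.

Lemma 5.1 applies with $R=S\smallsetminus P$. The types in $Q$ are algebraic by §2.2. Corollary 4.3, applied to $e_PV$, excludes $Q=W$. Hence $Q=H\oplus\mathbb C$ and $m=3$.

Let $f$ be the product of the idempotents selecting the nontrivial types for $F_1,\dots,F_k$. These handle groups act semisimply on $e_PV$, so $fe_P\ne0$. By (6.1), $N_x^2f\ne0$ for some nonseparating $x\subset P$.

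Thus for some $j\ge2$, the space $\mathrm{Gr}_j^{M(x)}V$ has a simple $\mathrm{Mod}(S_x)$-summand $X$ with $fX\ne0$. It occurs in the three weights $j$, $j-2$ and $-j$.

Take a handle $F\supset x$. Since $Q=H\oplus\mathbb C$, Lemma 5.1 gives $N_x^2e_w=0$. So $X$ contains none of the three wild $\mathrm{Mod}(F^c)$-factors. With $h=g-1$, we get
$$\dim V\ge3\dim X+3D(h).$$
It remains to show that $\dim X\ge D(h)/3$. This is clear if $X$ is wild.

Otherwise $X$ is a rational $\mathrm{Sp}(2h,\mathbb C)$-module with a weight having at least $h-3$ nonzero coordinates. Let $s\ge h-3$ be the sum of their absolute values. By saturation, every vector in $\{0,\pm1\}^h$ whose support has size at most $s$, and the parity of $s$, is a weight. Counting them gives
$$\dim X\ge\frac{3^h-1}{2}-h2^{h-1}.$$
The right side is $8$ for $h=4$, is $41$ for $h=5$, and is at least $(3^h-1)/6$ for $h\ge6$. In each case it is at least $D(h)/3$. ∎

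## 7. The case of nonunipotent twists

Call a module *small* if $\mathrm{Mod}(F)$ acts semisimply and the dimensions of its distinct types add up to at most $3$. The next lemma is proved in Section 9.

**Lemma 7.1.** *Let $Z$ be a module for a surface of genus $h\ge2$. Suppose that it satisfies the Heisenberg relations with a constant of order $\ell$, and that $\Lambda$ does not act unipotently.*

1. *$\ell^h$ divides $\dim Z$. If $\ell=1$, then $\dim Z\ge\beta(h)$.*
2. *If $\ell=2$ and $\dim Z=2^h$, then $Z$ has a single type. It has dimension $2$, and the eigenvalues of $t_a$ have ratio $\pm i$.*
3. *Suppose that $h\ge3$, that $Z$ is small, and that $\dim Z<\beta(h)$. Then $Z$ has two types, of dimensions $2$ and $1$, and $t_a^3=t_\delta=1$ on both. Every tensor product of $h$ of these types occurs in the restriction of $Z$ to $h$ disjoint handles.*

### 7.1. A trichotomy

Let $V$ be irreducible with $m\le3$. Suppose that $t_c$ has an eigenvalue $\lambda\ne1$, where $c$ is nonseparating or a boundary curve, and that $S_c$ has genus $g'\ge3$.

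The projection to $V_\lambda(c)$ is a wild idempotent for any handle in $S_c$. So Lemma 5.1 gives $Q=W$ or $Q=W\oplus\chi$. We identify $\chi$ with its value on $t_a$. The lemma also shows that $V_\mu(c')$ is small, with types in $Q$, for every nonseparating or boundary curve $c'$ and every $\mu\neq1$.

**Lemma 7.2.** *The twist $t_a$ is not unipotent on $W$, and one of the following holds.*

- **(A)** *There is a polynomial $f$ such that $f(t_a)$ has rank one on $W$ and kills $\chi$. If $Y$ is a small module of genus at least $2$ whose types lie in $Q$ and include $W$, then $f(t_a)Y$ satisfies the Heisenberg relations at $a^+$, and $\Lambda$ is not unipotent on it.*
- **(B)** *$W$ has eigenvalues $1,\mu$ and $\chi=\mu$, where $\mu$ has order $3$.*
- **(C)** *$\dim V\ge\beta(g')$.*

*Proof.* Let $Y_0$ be a simple $\mathrm{Mod}(S_c)$-factor of $V_\lambda(c)$. It is wild.

Suppose that $t_a$ is unipotent on $W$. By Corollary 4.3, $Y_0$ must have a type $\chi\ne1$. The $\chi$-eigenspaces of $t_a$ and $t_b$ then agree. By (F3) and (F1), $Y_0$ is trivial, a contradiction.

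Unless $W$ has eigenvalues $1,\mu$ and $\chi=\mu$, there is an eigenvalue $\mu\ne1$ of $W$ which is repeated or differs from $\chi$. We can then choose $f$ so that the image of $f(t_a)$ on $Q$ is the $\mu$-eigenline of $W$. On $f(t_a)Y$, the element $\iota$ is scalar and $t_a=\mu\ne1$. Lemma 3.1 gives (A).

Now let $W$ have eigenvalues $1,\mu$ and let $\chi=\mu$. If $\mu^6\ne1$, take $f(t)=t-\mu$. By (2.1), the Heisenberg constant is $\mu^6\neq1$, so (A) holds again. If $\mu^6=1$, then by §2.2 either (B) holds or $\mu=-1$.

If $\mu=-1$, nonseparating twists square to $1$ on $Y_0$. So pushes of a side of $c$ along nonseparating simple loops have scalar squares. For any two standard generators $x,y$, one of $xy^{\pm1}$ is such a loop. Hence their pushes commute up to a scalar.

These scalars form an invariant alternating pairing, so $Y_0$ satisfies the Heisenberg relations. Since $t_a^3\ne1$, Lemma 7.1(3) gives (C). ∎

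### 7.2. Proof of Theorem 1.6

By (5.1), $m\le3$. For $g\ge5$ we have
$$\beta(g-1)\ge4\beta(g-2)\ge4D(g-1),$$
so (C) does not occur.

Let $V'$ be the wild $\mathrm{Mod}(F^c)$-factor paired with $W$. It occurs in $V_\mu(a)$ for an eigenvalue $\mu\ne1$ of $W$, so it is small with types in $Q$. By (F3), $W$ is among its types.

In case (A), take a curve $a'$ in a second handle and put $Z=f(t_{a'})V'$. Then $\dim V\ge4\dim Z$, so $\dim Z<\beta(g-2)$, and Lemma 7.1(3) applies. In both cases (A) and (B) we therefore have
$$Q=W\oplus\chi,\qquad t_a^3=t_\delta=1\text{ on }Q.$$

**The case $\chi=1$.** We are in case (A). On $g$ disjoint handles, $V$ contains $W\otimes W\otimes U_3\otimes\dots\otimes U_g$ for all $U_i\in\{W,\chi\}$. Permuting the handles gives every such product with at least two factors $W$. Hence
$$\dim V\ge3^g-1-2g>(3^g-1)/2.$$

**The case $\chi\ne1$.** Let $\mu\ne1$ and $\mu'$ be the two eigenvalues of $W$.

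We first show that a nonzero small module $Y$ of genus $h\geq1$ with types in $Q$ has dimension at least $(3^h-1)/2$. This is clear for $h=1$. For $h\ge2$, the type $W$ occurs, because the abelianization has no element of order $3$. Lemma 3.1(1) gives $\dim Y_\mu(a)\ge3^{h-1}$, and induction applies to $Y_{\mu'}(a)$. Adding the two bounds proves the claim.

Neither $W$ nor $\chi$ is algebraic, so every $\mathrm{Mod}(F^c)$-factor of $V_\mu(a)$ is wild. Thus $V_\mu(a)\subset e_wV$, and $t_a=\mu$, $t_\delta=1$ on it. Lemma 3.1(1) and the claim give
$$\dim V\ge\dim V_\mu(a)+\dim V'\ge3^{g-1}+\frac{3^{g-1}-1}2=\frac{3^g-1}2 .$$

**Equality.** In this case $V=V_\mu(a)\oplus V_{\mu'}(a)$ and $V_{\mu'}(a)\cong V'$. So $e_wV=V$, and $t_a^3=t_\delta=1$ on $V$. Lemma 3.1(1) forces $\mu'=1$.

On $V_1(a)$, the element $\iota$ is scalar and the Heisenberg constant is $1$. Since $\dim V_1(a)<\beta(g-1)$, the group $\Lambda$ is unipotent on it by Lemma 7.1(1). Pushes along nonseparating simple loops have finite order, so $\Pi_{a^\pm}$ is trivial on $V_1(a)$.

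Let $a\cup a'$ bound either a subsurface of genus one, or a pair of pants with a boundary component $p$. Capping the sides of $a$ shows that $t_{a'}$ acts on $V_1(a)$ as $1$ in the first case, and as $t_p$ in the second.

The scalar $t_p$ is thus a cube root of unity. It has determinant $1$, and $\dim V\equiv1\pmod3$, so $t_p=1$. In both cases $V_1(a')=V_1(a)$. The two twists commute and have eigenvalues $1,\mu$, so $t_{a'}=t_a$.

Therefore all the groups $\Pi_p$ and all genus one bounding pair maps act trivially. By (F5) and (F6), $V$ factors through $\mathrm{Sp}(2g,\mathbb F_3)$. ∎

## 8. The case of genus four

**Lemma 8.1.** *If $g=3$ and a boundary twist acts on an irreducible module $V$ as $\lambda\ne1$, then $\dim V\ge16$.*

*Proof.* Every $\mathrm{Mod}(F^c)$-factor is wild. By (F1) and (F4), its dimension is at least $4$ and is divisible by the order of $\lambda$. We may therefore assume $m\le3$. Then
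$$V=(W\otimes V')\oplus(\chi\otimes V''),$$
where the second term may be absent. Apply Lemma 7.2. Case (C) gives $\dim V\ge28$.

In case (B), the number $\dim V_\mu(a)=\dim V'+\dim V''$ is at least $9$ by Lemma 3.1, and divisible by $3$ by (F1). It is not $9$, because $4$ and $5$ are coprime. Hence $\dim V\ge12+4$.

In case (A), Lemma 7.1 applies to $f(t_a)V\cong V'$. Suppose $\dim V'\ge6$. If $m=3$, then $\dim V\ge16$. If $m=2$, then $\dim V\ge12$, and restriction to three handles shows that $8$ divides $\dim V$.

Otherwise $\dim V'=4$ and the Heisenberg constant is $-1$. By Lemma 7.1(2), the only type of $V'$ is $W$, with eigenvalue ratio $\pm i$. Exchanging two handles shows that $V''$ could have only the type $\chi$, which (F1) and (F3) exclude. So $Q=W$.

The other eigenspace of $t_a$ has dimension $4$ and Heisenberg constant $1$. By Lemma 7.1(1), its eigenvalue is $1$, and therefore $t_\delta=1$. But (2.1) gives $t_\delta=(\pm i)^6=-1$, a contradiction. ∎

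**Proof of Theorem 1.4.** The counting arguments below are adapted from [KW, Lemma 2.2 and Proposition 2.3]. Let $g=4$, and let $V$ be wild and irreducible. Then $t_a$ is not scalar.

If a boundary twist is nontrivial, apply Lemma 8.1 to an eigenspace of $t_a$ and to the quotient by it. This gives $\dim V\ge32$.

If $t_a$ has an eigenvalue $\mu\ne1$, then $E_a=\ker(t_a-\mu)$ has dimension at least $16$. Suppose $\dim V/E_a\le6$. For nonseparating $c\subset F^c$, the twist $t_c$ is then unipotent on $V/E_a$ by (F4). So $E_c=E_a$, and likewise $E_c=E_b$, contradicting (F3). Thus $\dim V\ge23$.

Now let $V$ have unipotent twists, and suppose $\dim V<24$. By Theorem 4.4, Corollary 3.3 and (6.1), $N_a^2\ne0$. Restrict to four disjoint handles. A factor that is nontrivial on exactly $s$ of them contributes, with its permutations, at least $\binom4s2^s$ to the dimension. So $s\ne2,3$.

If $s=4$ occurs, the only nontrivial factor is a single $H^{\otimes4}$. Then $V$ has a factor $H\otimes V'$ with $V'\cong H^{\otimes3}$ on the remaining handles. This contradicts Corollary 4.3.

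So always $s\le1$. Group the handles into two disjoint subsurfaces of genus $2$, and let $I_1,I_2$ be the images of the augmentation ideals of their groups. By (F3), each composition factor for the product is trivial for one of the two groups. So $I_1I_2$ is nilpotent. By (F1), $I_i^2=I_i$, and hence $I_1I_2=0$.

Thus every nonseparating twist of $S_a$ fixes $N_aV$. These twists generate a group containing $t_a$, so $N_a^2=0$, a contradiction. ∎

## 9. Heisenberg relations in matrices

We prove Lemma 7.1, viewing $Z$ as a $\mathrm{Mod}(R^*)$-module.

### 9.1. Proof of part (1)

A simple $\Lambda$-module satisfying the relations has the form $X_0=(\mathbb C^\ell)^{\otimes h}$, where $u_i,v_i$ generate the matrix algebra of the $i$th factor. This gives the divisibility.

If $\ell=1$, then $Z$ contains a nontrivial character of $\Lambda$ together with its orbit. By (3.1) the orbit is not a point. For $h\ge3$, apply (F7).

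For $h=2$, the quotients of distinct members of the orbit form an $\mathrm{Sp}(4,\mathbb Z)$-invariant set of nontrivial characters of $\mathbb Z^4$. Such a character has an orbit of size $15$ if its order is $2$, and of size at least $80$ otherwise. Five characters have at most $20$ quotients, and at most $10$ if all of these have order $2$. So the orbit has at least $6=\beta(2)$ members.

### 9.2. The form of a twist

Let $\ell\in\{2,3\}$, and let $X=X_0\otimes X'$ be a module that is isotypic for $\Lambda$. Each mapping class acts as a tensor product of two operators, unique up to scalars. For nonseparating $a\subset R_0$, write $t_a=\tau_a\otimes\tau_a'$, and let $u_a$ be a push along $a$.

The operator $\tau_a$ commutes with $u_a$ and with the pushes in the other handles. So it is a polynomial in $u_a$. It conjugates the dual push $u_b$ to a multiple of $u_bu_a^{\pm1}$, and $u_b$ permutes the $\ell$ eigenspaces of $u_a$ cyclically.

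The ratios of consecutive eigenvalues of $\tau_a$ are therefore $r\theta^{\pm y}$, $y\in\mathbb Z/\ell$, and their product is $1$. It follows that the eigenvalues are proportional to
$$(1,\pm i)\quad(\ell=2),\qquad(1,1,\omega)\quad(\ell=3),$$
where $\omega$ is a primitive cube root of unity.

Scale $\tau_b$ so that the braid relation holds. Then $\mathbb C^\ell$ and $X'$ are $B_3$-modules, and $\tau_a\ne\tau_b$. By §2.2, $\mathbb C^2$ is simple, while $\mathbb C^3=W\oplus\chi$ with $\dim W=2$. This proves (2).

### 9.3. Proof of part (3)

Take a simple factor $X$ of $Z$ on which $\Lambda$ is nontrivial. It is $\Lambda$-isotypic by (F7), and $\ell\in\{2,3\}$ by (1). Suppose that $X'$ has a $B_3$-factor $U$ with $\dim U\ge2$.

If $\ell=3$, then $\iota$ has opposite values on $W$ and $\chi$ by (2.1). So the types in $W\otimes U$ differ from $\chi\otimes U$. Smallness makes $W\otimes U$ a sum of copies of one character, which Schur's lemma forbids.

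If $\ell=2$, smallness bounds the degree of the minimal polynomial of $t_a$ by $3$. So $\tau_a'$ is diagonalizable on $U$, with two eigenvalues of ratio $\pm i$. By §2.2, $U$ is $\mathbb C^2$ twisted by a character.

The projective image of $B_3$ on $\mathbb C^2$ is generated by two noncommuting elements of order $4$, so it is not dihedral. Thus $\mathrm{Sym}^2\mathbb C^2$ is simple, and $\mathbb C^2\otimes U$ has types of dimensions $3$ and $1$. This contradicts smallness.

So all $B_3$-factors of $X'$ are characters. Also, $X'$ is semisimple, being a summand of the tensor product $X_0^*\otimes X$ of semisimple modules. Hence $\tau_a'=\tau_b'$. By (F1) and (F3), the projective action of $\mathrm{Mod}(R_0)$ on $X'$ is trivial. We may therefore take $t_a=\tau_a\otimes1$ for every nonseparating $a\subset R_0$.

Suppose $\ell=2$, and write the eigenvalues of $t_a$ as $\kappa,i\kappa$. Let $J_a$ be the involution that is $+1$ on the first eigenspace and $-1$ on the second. It is a multiple of $u_a$.

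If $a,a',c$ bound a pair of pants with connected complement in $R_0$, then $J_c=\epsilon J_aJ_{a'}$ with $\epsilon=\pm1$. So $t_c=t_{a'}$ on the eigenspace $\{J_a=\epsilon\}$. The pushing group of one side of $a$ thus acts on this eigenspace by scalars, and so trivially by (3.1).

That group contains $t_a$ and $t_\delta t_a^{-2}$. Hence $1$ is an eigenvalue of $t_a$, and $t_\delta=1$ on its eigenspace. This contradicts (2.1), which gives $t_\delta=-1$.

Therefore $\ell=3$, and the eigenvalues of $t_a$ are $\kappa,\kappa\omega$. Choose a lantern of seven nonseparating curves in $R_0$. Their algebraic intersection numbers vanish, so their twists commute on $X$. The lantern relation then gives $\kappa^3=1$.

Thus $t_a^3=1$, and $t_\delta=1$ on both types by (2.1). Finally, the restriction of $X$ to the $h$ handles is a multiple of $(W\oplus\chi)^{\otimes h}$. ∎

## References

[BBT] B. Bakker, Y. Brunebarbe, J. Tsimerman, *The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms*, arXiv:2408.16441.

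[BGP] A. J. Berrick, V. Gebhardt, L. Paris, *Finite index subgroups of mapping class groups*, Proc. London Math. Soc. 108 (2014).

[BMS] H. Bass, J. Milnor, J.-P. Serre, *Solution of the congruence subgroup problem for $SL_n$ and $Sp_{2n}$*, Publ. Math. IHÉS 33 (1967).

[BP] M. Boggi, M. Pikaart, *Galois covers of moduli of curves*, Compositio Math. 120 (2000).

[Br] T. Brevidelli, *On the kernels of mapping class group representations of dimension at most $g(g-1)$*, arXiv:2612.01997.

[FH] J. Franks, M. Handel, *Triviality of some representations of $MCG(S_g)$ in $GL(n,\mathbb C)$, $Diff(S^2)$ and $Homeo(\mathbb T^2)$*, Proc. Amer. Math. Soc. 141 (2013).

[FM] B. Farb, D. Margalit, *A primer on mapping class groups*, Princeton University Press, 2012.

[Ka] Y. Kasahara, *Crossed homomorphisms and low dimensional representations of mapping class groups of surfaces*, Trans. Amer. Math. Soc. 377 (2024).

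[Ko] M. Korkmaz, *Low-dimensional linear representations of mapping class groups*, J. Topology 16 (2023).

[KSZZ] J. Kaufmann, N. Salter, Z. Zhang, X. Zhong, *Linear representations of the mapping class group of dimension at most $3g-3$*, arXiv:2507.11365.

[KW] I. Kim, X. Wan, *Dimensions and rigidity of complex representations of mapping class groups*, arXiv:2612.25682.

[M1] T. Mochizuki, *Asymptotic behaviour of tame nilpotent harmonic bundles with trivial parabolic structure*, J. Differential Geom. 62 (2002), arXiv:math/0212232.

[M2] T. Mochizuki, *Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules*, I, II, Mem. Amer. Math. Soc. 185 (2007).

[Me] J. Mennicke, *Zur Theorie der Siegelschen Modulgruppe*, Math. Ann. 159 (1965).

[TW] I. Tuba, H. Wenzl, *Representations of the braid group $B_3$ and of $SL(2,\mathbb Z)$*, Pacific J. Math. 197 (2001).

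[TZ] P. H. Tiep, A. E. Zalesskii, *Minimal characters of the finite classical groups*, Comm. Algebra 24 (1996).

[W] *Representations of $\mathrm{Aut}(F_n)$ and the baby Wiegold conjecture*, arXiv:2612.18979.
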